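\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
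\newcommand{\fq}{\mathfrak{q}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\taut}{\mathrm{taut}}

\title{$W$-algebras of projective surfaces and the AGT correspondence
for Quot schemes and stable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach to any smooth projective surface $S$ and any $r\geq 1$ a freely generated vertex superalgebra $\cW_r(S)$, using a Miura transformation over the cohomology ring of $S$.
We prove that the homology of the Quot schemes of points of a rank $r$ vector bundle on $S$ is a Verma module of $\cW_r(S)$.
The same algebra acts on the tautological homology of the moduli spaces of stable sheaves of rank $r$, and the virtual fundamental classes form a Whittaker vector.
As an application, we obtain constraints which reduce all descendent integrals to Donaldson invariants.
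\end{abstract}

\section{Introduction}

The Alday-Gaiotto-Tachikawa (AGT) correspondence \cite{AGT} predicts that $W$-algebras act on the cohomology of moduli spaces of instantons.
For framed sheaves of rank $r$ on the plane, it is a theorem of Schiffmann-Vasserot \cite{SV} and Maulik-Okounkov \cite{MO}.
The localized equivariant cohomology is a Verma module of the principal $W$-algebra of $\mathfrak{gl}_r$, and the fundamental classes form a Whittaker vector.
The two sides are linked by a homomorphism from an affine Yangian to the current algebra of the $W$-algebra.
Kodera-Ueda \cite{KU} built such homomorphisms for rectangular $W$-algebras, with a view to parabolic sheaves.
Our aim is to keep the principal $W$-algebra and to replace the plane by an arbitrary smooth projective surface $S$.

In rank one the answer is classical.
Nakajima \cite{Na} and Grojnowski \cite{Gr} identified the homology of the Hilbert schemes of points with the Fock module of a Heisenberg algebra modelled on $H^*(S)$.
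In rank $r$, Baranovsky \cite{Ba} constructed a Heisenberg action, but this algebra is too small to generate the homology.
Physical arguments \cite{GGP,FG} predict a larger vertex algebra depending on $S$ and $r$.

The closest earlier results are the following.
Negut \cite{Ne1,Ne2} constructed an action of the $q$-deformed $W$-algebra of $\mathfrak{gl}_r$ on the $K$-theory of moduli spaces of stable sheaves, under assumptions which make these spaces smooth.
Under such assumptions the affine Yangian of $\mathfrak{gl}_1$ acts on their cohomology; see Pfammatter \cite{P}.
Mellit-Minets-Schiffmann-Vasserot \cite{MMSV} defined a deformed $W_{1+\infty}$-algebra for every $S$, and let it act on the descendent algebra and on virtual tautological classes.
They found Heisenberg and Virasoro subalgebras in it, the latter with the central charge given below.
In their algebra the rank enters only as the value of a central element, and the descendent algebra is a module which is neither irreducible nor of highest weight.
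We construct the vertex algebra with $r$ families of generators which underlies these operators, and we identify the modules.

We now describe the main theorem.
The vertex superalgebra $\cW_r(S)$ is defined in Section~\ref{sec:surface} from the ring $H^*(S)$, its intersection form, and the canonical class $K_S$.
It has generators $W^{(k)}(\gamma)$ of weight $k=1,\ldots,r$, linear in $\gamma\in H^*(S)$.
For a vector bundle $E$, let $\Quot_S(E,n)$ be the Quot scheme of its quotients of length $n$.
Fix an ample class $H$ and a line bundle $\mathcal L$ with $\gcd(r,\mathcal L\cdot H)=1$.
Let $M_n$ be the moduli space of stable sheaves of rank $r$ with determinant $\mathcal L$ and $c_2=n$.
The descendent algebra $\Lambda_S$ is the free supercommutative algebra on symbols for the K\"unneth components of the Chern character of a universal sheaf.

\begin{thm}[Theorems~\ref{thm:vertex}, \ref{thm:Whittaker}, \ref{thm:stable}, \ref{thm:Quot}]\label{thm:intro}
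Let $S$ be any smooth projective surface.
\begin{enumerate}
\item The elements $W^{(k)}(\gamma)$ freely generate $\cW_r(S)$, which has a conformal vector of central charge $r\chi(S)+(r^3-r)K_S^2$.
\item For every vector bundle $E$ of rank $r$, the space $\bigoplus_n H_*(\Quot_S(E,n))$ is the Verma module of $\cW_r(S)$ whose highest weight is given by the Chern classes of $E$.
\item The descendent algebra $\Lambda_S$ is the universal Whittaker module of $\cW_r(S)$.
The action descends to $H^{\taut}=\bigoplus_n \Lambda_S\cap[M_n]^{\vir}$, the intersection pairing is invariant, and
\[
 W^{(k)}_m(\gamma)\,[M_n]^{\vir}=(-1)^{r-1}\delta_{k,r}\delta_{m,1}\Big(\int_S\gamma\Big)[M_{n-1}]^{\vir}\qquad(m\geq1).
\]
\end{enumerate}
In 2 and 3, the modes $W^{(1)}_{\pm1}(\gamma)$ are the Hecke operators of length one.
\end{thm}

Part 2 is the Nakajima-Grojnowski theorem in arbitrary rank.
It determines the cohomology ring of $\Quot_S(E,n)$ from $H^*(S)$, $K_S$ and $c(E)$ (Corollary~\ref{cor:ring}).
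In part 3, $H^{\taut}$ is the whole homology when $S$ is a K3 or a del Pezzo surface.
For every $S$, part 3 gives linear constraints on descendent integrals, analogous to Nekrasov's Dyson-Schwinger equations on the plane \cite{Nek}.
They express each descendent integral over $M_n$ through Donaldson invariants of the spaces $M_{n'}$ with $n'\leq n$ (Corollary~\ref{cor:constraints}).

A general surface has no torus action, so the methods of \cite{SV,MO} do not apply to it.
We use their result to prove an integrality statement instead: on the descendent algebra of the plane, the $W$-currents are differential operators in which each derivative carries a factor of the Euler class of $\bbC^2$.
Operators of this kind make sense on any surface and satisfy the same relations there.
The rule for passing to $S$ goes back to the rank one theory \cite{Le,LQW,CG}, and we use it in a form close to Negut's notion of an action \cite{Ne1}.
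The modules are then identified by computing the leading terms of the currents.
For Quot schemes we also use the Betti numbers, which were recently obtained by Jindal-Kaushik-Monavari-Ricolfi-Schlegel Mejia \cite{JKMRS}.

Two points remain open.
On the whole homology of $M_n$ for a general surface, we obtain the action only after passing to an associated graded space (Corollary~\ref{cor:instanton}); thus we do not prove the conjecture of \cite{MMSV} that the action extends beyond tautological classes.
Also, $\cW_r(S)$ preserves the first Chern class, while the vertex algebra of \cite{FG} should contain further fields attached to curves in $S$.

Sections~\ref{sec:Miura} and \ref{sec:current} treat an integral form of the principal $W$-algebra.
In Section~\ref{sec:surface} we define $\cW_r(S)$.
Section~\ref{sec:Hecke} recalls the Hecke operators, and Section~\ref{sec:Whittaker} constructs the action on the descendent algebra.
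Stable sheaves and Quot schemes are treated in Sections~\ref{sec:stable} and \ref{sec:Quot}.

\section*{Notations for parameters}

We fix $r\geq1$ and put $\rho_i=(r+1)/2-i$.
The ring $R=\bbC[\kappa,\hbar]$ is graded by $\deg\kappa=1$ and $\deg\hbar=2$, and $\fm=(\kappa,\hbar)$.
We sometimes write $\kappa=s_1+s_2$ and $\hbar=s_1s_2$.
We use the bracket $\{P,Q\}=\hbar^{-1}[P,Q]$.

The surface $S$ is complex and connected.
The ring $A=H^*(S,\bbC)$ is an $R$-algebra by $\kappa\mapsto K_S$ and $\hbar\mapsto c_2(S)$.
Homology means Borel-Moore homology with complex coefficients.
Commutators, transposes and symmetric algebras follow the Koszul sign rule.

\section{Miura transformation}\label{sec:Miura}

Let $\cH=R[\partial^mb_i\mid 1\leq i\leq r,\ m\geq0]$ be the Heisenberg vertex algebra over $R$ with
\[
 b_i(z)=\sum_n b_{i,n}z^{-n-1},\qquad [b_{i,m},b_{j,n}]=-\hbar\, m\,\delta_{i,j}\delta_{m+n,0}.
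\]
It has two gradings: $\partial^mb_i$ has weight $m+1$ and degree $1$, and elements of $R$ have weight $0$.
For $v$ of weight $w$ we put $v_n=v_{(n+w-1)}$, and we extend this notation linearly.
Define elements $W^{(k)}$ of weight and degree $k$ by
\begin{equation}\label{eq:Miura}
 (\kappa\partial-b_1)\cdots(\kappa\partial-b_r)=\sum_{k=0}^r(-1)^kW^{(k)}(\kappa\partial)^{r-k}.
\end{equation}
Over the fraction field of $R$, the elements $W^{(1)},\ldots,W^{(r)}$ freely generate a vertex algebra, the principal $W$-algebra of $\mathfrak{gl}_r$ \cite{FL,AM}.
Let $\cW\subset\cH$ be the $R$-span of its PBW basis; compare \cite[Appendix~B]{BFN}.

\begin{lem}\label{lem:integral}
The $R$-module $\cW$ is a direct summand of $\cH$.
It is a vertex subalgebra, and $\hbar^{-1}v_{(s)}w\in\cW$ for $v,w\in\cW$ and $s\geq0$.
\end{lem}
\begin{proof}
Modulo $\fm$, the PBW basis reduces to nonzero multiples of the monomials in $\partial^me_k(b_1,\ldots,b_r)$, where $e_k$ is the elementary symmetric polynomial.
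These monomials are linearly independent.
Each weight space of $\cH$ is a graded free $R$-module of finite rank, so the graded Nakayama lemma gives the first assertion.
Hence $\cW$ is the intersection of $\cH$ with the $W$-algebra over the fraction field.
Both of these are stable under the operations in question.
\end{proof}

\begin{exam}
Put $J=W^{(1)}=\sum_ib_i$ and
\[
 T=\frac12\sum_ib_i^2-\kappa\sum_i\rho_i\partial b_i=\frac12J^2-W^{(2)}-\frac{r-1}{2}\kappa\partial J,
\]
where $W^{(k)}=0$ for $k>r$.
Then $-T/\hbar$ is a conformal vector, and we have
\begin{equation}\label{eq:Vir}
\begin{gathered}
 \{J_m,J_n\}=-rm\,\delta_{m+n,0},\qquad \{T_m,J_n\}=nJ_{m+n},\\
 \{T_m,T_n\}=(n-m)T_{m+n}+\frac{m^3-m}{12}\big(r\hbar+(r^3-r)\kappa^2\big)\delta_{m+n,0}.
\end{gathered}
\end{equation}
\end{exam}

\section{Current algebra}\label{sec:current}

Put $\alpha_{i,n}=b_{i,n}+\delta_{n,0}\kappa\rho_i$.
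Let $\fh_{m,d}$ consist of the possibly infinite $\bbC$-linear combinations of normally ordered monomials
$\kappa^a\hbar^c\alpha_{i_1,n_1}\cdots\alpha_{i_s,n_s}$ with $\sum n_j=m$ and $a+2c+s=d$.
We call $m$ the mode number.
The sum $\fh=\bigoplus_{m,d}\fh_{m,d}$ is an $R$-algebra closed under $\{\ ,\ \}$.
It contains the \emph{normally ordered sums}
\begin{equation}\label{eq:sum}
 \sum_{j\geq0}X_jY_j,\qquad X_j\in\fh_{m-m_j,d'},\quad Y_j\in\fh_{m_j,d''},\quad m_j\to\infty.
\end{equation}
We say that a bigraded $R$-subalgebra of $\fh$ is \emph{saturated} if it is closed under $\{\ ,\ \}$ and contains the sum (\ref{eq:sum}) whenever it contains all $X_j$ and $Y_j$.

Define $\fd\in\fh_{0,3}$ by
\begin{equation}\label{eq:Lehn}
 \fd=\sum_i\sum_{l+m+n=0}{:}\alpha_{i,l}\alpha_{i,m}\alpha_{i,n}{:}
 +3\kappa\sum_{n>0}n\Big(\sum_i\alpha_{i,-n}\alpha_{i,n}+2\sum_{i<j}\alpha_{j,-n}\alpha_{i,n}\Big).
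\end{equation}
For $r=1$ this is Lehn's operator \cite{Le}.
In general it is the iterated Yangian coproduct of that operator, as in the construction of \cite{KU} for rectangular $W$-algebras.

\begin{dfn}
Let $\fU$ be the smallest saturated subalgebra of $\fh$ containing $J_1$, $J_{-1}$ and $\fd$.
\end{dfn}

We will prove properties of $\fU$ by checking that the elements having them form a saturated subalgebra.

Set $\alpha_i(z)=\sum_n\alpha_{i,n}z^{-n}$ and $\nabla=\kappa z\partial_z$, and write
\begin{equation}\label{eq:cylinder}
 (\nabla-\alpha_1(z))\cdots(\nabla-\alpha_r(z))=\sum_{k=0}^r(-1)^k\Big(\sum_nU^{(k)}_nz^{-n}\Big)\nabla^{r-k}.
\end{equation}
After replacing $\nabla$ by $\nabla-(r-1)\kappa/2$, the left-hand side equals $z^r$ times the operator (\ref{eq:Miura}).
Hence the $U^{(k)}_n$ are the modes of an element $U^{(k)}\in W^{(k)}+\sum_{l<k}\bbC\kappa^{k-l}W^{(l)}$, and $U^{(1)}=J$.

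\begin{prop}\label{prop:generation}
We have $v_n\in\fU$ for all $v\in\cW$ and $n\in\bbZ$.
\end{prop}
\begin{proof}
Call $v$ good if all its modes lie in $\fU$.
Good elements form an $R$-module stable under $\partial$, under normally ordered products, and under $\hbar^{-1}v_{(s)}w$ for $s\geq0$.
For the last operation, note that the modes of $v_{(s)}w$ are finite sums of commutators.

Put $C=J^3-3JU^{(2)}+3U^{(3)}$.
It lies in $\cW$ because multiplication by $J$ is the operator $J_{(-1)}$.
Write $\alpha'$ for the derivative of $\alpha$ by $\nabla$.
The series $\sum_nU^{(k)}_nz^{-n}$ for $k=2,3$ are
\[
 e_2(\alpha)-\sum_j(j-1)\alpha_j',\qquad
 e_3(\alpha)-\sum_{i<j}\big((i-1)\alpha_i'\alpha_j+(j-2)\alpha_i\alpha_j'\big)+\sum_j\binom{j-1}{2}\alpha_j''.
\]
Thus $\sum_nC_nz^{-n}$ equals $\sum_i{:}\alpha_i^3{:}+3\sum_{i<j}\alpha_i\alpha_j'$ up to a total derivative.
Taking the constant term, and then commuting with $J_n$, we obtain
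\begin{equation}\label{eq:C}
 \fd=C_0+3\kappa\sum_{n>0}nJ_{-n}J_n,\qquad \{\fd,J_n\}=6nT_n+3r\kappa\,n|n|J_n.
\end{equation}
The second formula gives $T_{\pm1}\in\fU$.
By (\ref{eq:Vir}), $J$ is good.
By (\ref{eq:C}) again we have $T_n\in\fU$ for $n\neq0$, and $T_0=-\{T_1,T_{-1}\}/2$.
Hence $T$ is good, and so is every element of $\cW$ of weight at most two.

Let $C'$ be the component of $C$ of weight three.
The first formula of (\ref{eq:C}) now gives $C'_0\in\fU$.
By the commutator formula and Lemma~\ref{lem:integral}, $\{T_n,C'_0\}+2nC'_n$ is a mode of an element of $\cW$ of weight at most two.
So $C'$ is good.
Define good elements $P_k$ of weight and degree $k$ by
\[
 P_1=J,\qquad P_{k+1}=-\frac{1}{3k\hbar}\,C'_{(1)}P_k.
\]
Since $C'\equiv\sum_ib_i^3$, Wick's theorem gives $P_k\equiv\sum_ib_i^k$ modulo $\fm\cH$.
By Newton's identities, $W^{(k)}$ differs from a normally ordered polynomial in $P_1,\ldots,P_k$ by an element of $\cW\cap\fm\cH=\fm\cW$.
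This element has degree $k$, so it involves only the $W^{(l)}$ with $l<k$.
By induction, every $W^{(k)}$ is good.
\end{proof}

Let $\theta$ be the $R$-linear anti-involution of $\fh$ given by $\alpha_{i,n}\mapsto\alpha_{r+1-i,-n}$.
It exchanges $J_1$ and $J_{-1}$, fixes $\fd$, and sends normally ordered sums to normally ordered sums.
Hence it preserves $\fU$.
Applying (\ref{eq:cylinder}) to $z^{u/\kappa}$, we find
\[
 \mathcal U_n(u):=\sum_k(-1)^kU^{(k)}_nu^{r-k}
 =\sum_{n_1+\cdots+n_r=n}\ \prod_{i=1}^r\Big(\delta_{n_i,0}\big(u-\kappa\textstyle\sum_{j>i}n_j\big)-\alpha_{i,n_i}\Big).
\]
Reversing the order of the factors gives $\theta\,\mathcal U_n(u)=\mathcal U_{-n}(u-n\kappa)$.
In particular,
\begin{equation}\label{eq:theta}
 \theta(U^{(k)}_0)=U^{(k)}_0,\qquad \theta(W^{(k)}_n)\in W^{(k)}_{-n}+\sum_{l<k}\bbC\kappa^{k-l}W^{(l)}_{-n}.
\end{equation}

\section{$W$-algebras of surfaces}\label{sec:surface}

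Let $\Delta_s\colon A\to A^{\otimes s}$ be the push-forward along the diagonal, with $\Delta_0=\int_S$.
We write $\Delta_2\gamma=\sum\gamma'\otimes\gamma''$.
Consider a Weyl algebra over $R$ with generators $t_i$ and relations $[t_i,t_j]=\hbar\omega_{ij}$, where $\omega_{ij}\in\bbC$.
Introduce generators $t_i(\gamma)$, linear in $\gamma\in A$ and of the parity of $\gamma$, subject to $[t_i(\gamma),t_j(\delta)]=\omega_{ij}\int_S\gamma\delta$.
For a word $P=c\,t_{i_1}\cdots t_{i_s}$ with $c\in R$, we set
\[
 P(\gamma)=\sum t_{i_1}(\gamma_1)\cdots t_{i_s}(\gamma_s),\qquad\text{where }\Delta_s(c\gamma)=\sum\gamma_1\otimes\cdots\otimes\gamma_s.
\]

\begin{lem}\label{lem:transfer}
The element $P(\gamma)$ depends only on the class of $P$ in the Weyl algebra, and
\begin{equation}\label{eq:transfer}
 1(\gamma)=\int_S\gamma,\quad (PQ)(\gamma)=\sum P(\gamma')Q(\gamma''),\quad [P(\gamma),Q(\delta)]=\{P,Q\}(\gamma\delta).
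\end{equation}
\end{lem}
\begin{proof}
The tensor $\Delta_s\gamma$ is symmetric.
Contracting two of its factors by the intersection form gives $\Delta_{s-2}(c_2(S)\gamma)$.
Therefore the defining relations are respected.
The product formula is the coassociativity of $\Delta_2$.
For words $P$ and $Q$, the Leibniz rule writes $[P,Q]$ as $\hbar$ times a sum of words, one for each choice of a letter of $P$ and a letter of $Q$.
The same expansion applies to $[P(\gamma),Q(\delta)]$, and contracting a factor of $\Delta_s\gamma$ with a factor of $\Delta_t\delta$ gives $\Delta_{s+t-2}(\gamma\delta)$.
\end{proof}

Let $\cH_S$ be the Heisenberg vertex superalgebra with
\[
 [b_{i,m}(\gamma),b_{j,n}(\delta)]=-m\,\delta_{i,j}\delta_{m+n,0}\int_S\gamma\delta.
\]
The rule above gives an element $v(\gamma)\in\cH_S$ for each $v\in\cH$, with modes $v_n(\gamma)$.

\begin{dfn}
The vertex superalgebra $\cW_r(S)$ is the subalgebra of $\cH_S$ generated by $W^{(k)}(\gamma)$ for $k=1,\ldots,r$ and $\gamma\in A$.
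\end{dfn}

A \emph{representation of $\fU$ over $S$} is a superspace $V$ with an even linear map $\fU\otimes_RA\to\operatorname{End}V$, $P\otimes\gamma\mapsto P(\gamma)$, satisfying (\ref{eq:transfer}) and two continuity conditions.
First, for fixed $d$, each vector is killed by $P(\gamma)$ for all $P\in\fU_{m,d}$ with $m$ large.
Second, a normally ordered sum of elements of $\fU$ acts as the sum of its terms.
By Lemma~\ref{lem:transfer}, $\cH_S$ is an example.

An \emph{ordered monomial} is a product of modes $W^{(k)}_n(\gamma)$ in a fixed order, where $\gamma$ runs over a fixed homogeneous basis of $A$ and no odd mode is repeated.

\begin{thm}\label{thm:vertex}
The elements $W^{(k)}(\gamma)$ freely generate $\cW_r(S)$, and $-T(1)$ is a conformal vector of central charge $r\chi(S)+(r^3-r)K_S^2$.
Every representation of $\fU$ over $S$ is a $\cW_r(S)$-module, in which $W^{(k)}(\gamma)$ has modes $W^{(k)}_n(\gamma)$.
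\end{thm}
\begin{proof}
Regard the $b_i(\gamma)$ as the coordinates $\int_S\gamma b_i$ on the superspace $A^r$.
The term of $W^{(k)}(\gamma)$ of top degree in the $b_i$ is then $\int_S\gamma\,e_k(b_1,\ldots,b_r)$.
The map $(e_1,\ldots,e_r)\colon A^r\to A^r$ is \'etale at a point whose coordinates are distinct scalars, and so is the induced map on jets.
Hence these top terms and their derivatives are algebraically independent.
It follows that the ordered monomials in the $W^{(k)}_n(\gamma)$ with $n\leq-k$, applied to the vacuum, are linearly independent in $\cH_S$.

Let $V$ be a representation of $\fU$ over $S$.
By Proposition~\ref{prop:generation}, the modes $v_n(\gamma)$ for $v\in\cW$ define fields on $V\oplus\cH_S$.
By Lemma~\ref{lem:integral} and (\ref{eq:transfer}), we have
\[
 [v_{(m)}(\gamma),w_{(n)}(\delta)]=\sum_{s\geq0}\binom ms\big(\hbar^{-1}v_{(s)}w\big)_{(m+n-s)}(\gamma\delta).
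\]
So these fields are mutually local.
By \cite{Li} they generate a vertex superalgebra $\mathcal V$, and $V$ is a $\mathcal V$-module.
Moreover, the field of $(v_{(-1)}w)(\gamma)$ is the sum of the normally ordered products of the fields of $v(\gamma')$ and $w(\gamma'')$.
Thus $\mathcal V$ is generated by the fields of the $W^{(k)}(\gamma)$.

The element $\hbar^{-1}W^{(k)}_{(s)}W^{(l)}$ has degree $k+l-2$.
Hence, in any $\mathcal V$-module, $[W^{(k)}_m(\gamma),W^{(l)}_n(\delta)]$ is a sum of products of modes whose upper indices add up to at most $k+l-2$, and this sum is finite on each vector.
Induction on the sum of the upper indices gives the following.
\begin{itemize}
\item[$(*)$] If a module is generated by a vector on which some of the modes act by scalars, then it is spanned by the ordered monomials in the other modes applied to this vector.
\end{itemize}
Applied to the vacuum, $(*)$ shows that $\mathcal V$ is spanned by the monomials of the first paragraph.
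Restriction to $\cH_S$ maps $\mathcal V$ onto $\cW_r(S)$, where these monomials are independent.
Hence $\mathcal V\cong\cW_r(S)$, and it is freely generated.
Finally, $-T(1)$ is a conformal vector of $\cH_S$, and its central charge is read from (\ref{eq:Vir}).
\end{proof}

\begin{lem}\label{lem:density}
Let $V$ be a representation of $\fU$ over $S$, and let $P\in\fU$ have mode number $m$.
On any finite set of vectors, $P(\gamma)$ agrees with a noncommutative polynomial of mode number $m$ in the operators $J_{\pm1}(\delta)$ and $\fd(\delta)$, $\delta\in A$.
\end{lem}
\begin{proof}
The elements with this property form a saturated subalgebra.
This follows from (\ref{eq:transfer}), which gives $\{P,Q\}(\gamma)=[P(\gamma),Q(1)]$, and from the continuity conditions.
\end{proof}

\section{Descendent algebra and Hecke operators}\label{sec:Hecke}

Let $\Lambda=R[p_1,p_2,\ldots]$ with $\deg p_k=k$, and put $\xi_k=\hbar\,\partial/\partial p_k$, which has degree $2-k$.
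Let $\cD$ be the algebra of operators on $\Lambda$ of the form $\sum_\nu f_\nu\xi^\nu$, where $\nu$ runs over all multi-indices and $f_\nu\in\Lambda$.
It is closed under $\{\ ,\ \}$.
A sequence in $\cD$ tends to zero pointwise on $\Lambda$ if and only if each coefficient $f_\nu$ eventually vanishes.
In particular $\cD$ contains all pointwise finite sums of its elements.

The \emph{descendent algebra} $\Lambda_S$ is the free supercommutative algebra on $p_k(\gamma)$, for $k\geq1$ and $\gamma\in A$, linear in $\gamma$.
Let $\xi_k(\gamma)$ act as the derivation sending $p_j(\delta)$ to $\delta_{j,k}\int_S\gamma\delta$.
A given element of $\Lambda_S$ is killed by $\xi^\nu(\gamma)$ for all but finitely many $\nu$.
Hence $P(\gamma)$ acts on $\Lambda_S$ for every $P\in\cD$, the assignment $P\mapsto P(\gamma)$ is continuous for pointwise convergence, and (\ref{eq:transfer}) holds.

We grade $\Lambda_S$ by \emph{order}, giving $p_k(\gamma)$ order $k$.
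If $Q=\kappa^a\hbar^cp^\mu\xi^\nu$ has degree $d$, then
\begin{equation}\label{eq:order}
 Q(\gamma)\ \text{ changes the order by }\ d-a-2c-2|\nu|,
\end{equation}
where $|\nu|$ is the number of derivatives.

Define $y(u)$ and $\varphi_k(u)\in R[u]$ by
\begin{gather*}
 y(u)=u^r\exp\Big(-\sum_{k\geq1}\frac{p_k}{k}u^{-k}\Big),\\
 \hbar\varphi_k(u)=u^k-(u+s_1)^k-(u+s_2)^k+(u+\kappa)^k.
\end{gather*}
For example $\varphi_3(u)=6u+3\kappa$.
Let $\Res$ denote the coefficient of $u^{-1}$ in the expansion at infinity, and put
\[
 \se=-\Res\, y(u+\kappa)\,e^{\sum_k\varphi_k(u)\xi_k},\qquad
 \sff_j=\Res\, u^jy(u)^{-1}e^{-\sum_k\varphi_k(u)\xi_k},\qquad \sff=\sff_0.
\]
The elements $\se,\sff\in\cD$ have degrees $1+r$ and $1-r$.

Let $\cE$ be a flat family of torsion-free sheaves of rank $r$ on $S\times X$.
We send $p_k(\gamma)$ to $\int_S\gamma\cdot k!\ch_k(\cE)\in H^*(X)$, so that $\Lambda_S$ acts on $H_*(X)$ by cap product.
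We consider two sequences $(X_n)_{n\in\bbZ}$ of such parameter spaces: the spaces $M_n$ of Section~\ref{sec:stable}, and the Quot schemes of Section~\ref{sec:Quot} with their universal subsheaves.
Both are closed under modifications at a point within torsion-free sheaves.
Indeed, such modifications preserve slope stability and the double dual.

Let $Z_n$ parametrize inclusions $E'\subset E$ with $E\in X_n$, $E'\in X_{n+1}$, and $E/E'\cong\cO_x\otimes L$ for a point $x\in S$ and a line $L$.
It has maps $\pi$, $\pi'$ and $x$ to $X_n$, $X_{n+1}$ and $S$.
Choose locally free resolutions $V_1\to V_0$ and $V_1'\to V_0'$ of the families on $S\times X_n$ and $S\times X_{n+1}$.
Then $Z_n$ has two descriptions.
\begin{itemize}
\item It is the zero locus of a section of $V_1^\vee\otimes L$ on the bundle of rank one quotients $L$ of $V_0$.
\item It is the zero locus of a section of $L^{-1}\otimes V_0'\otimes K_S^{-1}$ on the bundle of lines $L\subset V_1'\otimes K_S^{-1}$.
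\end{itemize}
The second holds because $\operatorname{Ext}^1(\cO_x,E')$ is the kernel of $V_1'\to V_0'$ at $x$, twisted by $K_S^{-1}$.
The localized Euler classes define virtual pull-backs $\pi^!$ and $\pi'^!$.
The \emph{Hecke operators} are
\[
 \fq_{-1}(\gamma)=(-1)^r\pi'_*\big(x^*\gamma\cap\pi^!(\cdot)\big),\qquad
 \fq_1(\gamma)=\pi_*\big(x^*\gamma\cap\pi'^!(\cdot)\big).
\]
The next formulas are due to Negut; see \cite[Section~2]{MMSV}.

\begin{lem}\label{lem:Hecke}
For $g\in\Lambda_S$, $\zeta\in H_*(X_n)$ and $\zeta'\in H_*(X_{n+1})$, we have
\begin{align*}
 \pi_*(x^*\gamma\cdot\pi'^*g\cap\pi^!\zeta)&=(\sff(\gamma)g)\cap\zeta,\\
 (-1)^r\pi'_*(x^*\gamma\cdot\pi^*g\cap\pi'^!\zeta')&=(\se(\gamma)g)\cap\zeta'.
\end{align*}
\end{lem}
\begin{proof}
Put $\ell=c_1(L)$.
The Grothendieck-Riemann-Roch theorem for the diagonal of $S$ gives
\[
 \pi'^*p_k(\delta)=\pi^*p_k(\delta)-x^*(\varphi_k(\ell)\delta).
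\]
These substitutions are the exponentials in $\sff$ and $\se$.
The series $y(u)$ evaluates to $\prod(u-v)$ over the Chern roots $v$ of $V_0$, divided by the same product for $V_1$.
By the projective bundle formula, the virtual push-forward of $\ell^j$ to $S\times X_n$ is $\Res u^jy(u)^{-1}$.
Likewise its virtual push-forward to $S\times X_{n+1}$ is $(-1)^{r-1}\Res u^jy(u+\kappa)$.
Integrating over $S$ gives the assertion.
\end{proof}

\section{Whittaker module}\label{sec:Whittaker}

Let $M(r,n)$ be the moduli space of framed torsion-free sheaves on $\mathbb P^2$.
A torus acts with weights $s_1,s_2$ on the coordinate functions of $\bbC^2$ and $a_1,\ldots,a_r$ on the framing.
Put $\bbF=\bbC(s_1,s_2,a_1,\ldots,a_r)$, and let $F_n$ be the equivariant cohomology of $M(r,n)$ with scalars extended to $\bbF$.
We need the following form of the AGT correspondence for the plane, translated to our sign conventions.

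\begin{thm}[\cite{MO}, Sections~12.2 and 14.1; see also \cite{SV}]\label{thm:plane}
The space $\bigoplus_nF_n$ can be identified with the Fock module of $\fh$ over $\bbF$ on which $\alpha_{i,0}=a_i$, with $F_n$ the subspace of level $n$, in such a way that $J_{\pm1}$ acts as $\fq_{\pm1}([0])$ and $\fd$ acts as multiplication by $3!\ch_3(\cE|_0)$.
Here $0$ is the origin of $\bbC^2$.
\end{thm}

In \cite{MO} the last statement is written for the tautological bundle $\mathcal T$ of rank $n$.
The relation is $3!\ch_3(\cE|_0)=\sum_ia_i^3-6\hbar c_1(\mathcal T)-3\hbar\kappa n$.

\begin{prop}\label{prop:action}
There is a homomorphism of $R$-algebras $\fU\to\cD$ with
\[
 J_{-1}\mapsto\se,\qquad J_1\mapsto\sff,\qquad \fd\mapsto p_3,\qquad J_0\mapsto p_1.
\]
It preserves $\{\ ,\ \}$ and normally ordered sums, and it sends $\fU_{m,d}$ to operators of degree $d-mr$.
\end{prop}
\begin{proof}
Define a ring homomorphism $\iota\colon\Lambda\to\prod_nF_n$ by $p_k\mapsto k!\ch_k(\cE|_0)$.
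We first show that it is injective.
Restrict to the fixed points whose first partition is $(\lambda_1,\ldots,\lambda_N)$ and whose other partitions are empty.
There $p_k$ equals a constant independent of $\lambda$ minus
\[
 \sum_{i=1}^N\big((x_i+s_2)^k-x_i^k\big),\qquad x_i=a_1+(i-1)s_2+\lambda_is_1.
\]
The points $(x_1,\ldots,x_N)$ are Zariski dense in $\bbF^N$, and the displayed polynomials for $2\leq k\leq N+1$ are algebraically independent over $\bbF$.
Also $p_1=\sum_ia_i$ is transcendental over $R$.
Hence $\iota$ is injective.

The algebra $\fh$ acts on $\prod_nF_n$.
Let $\mathfrak a_{m,d}$ consist of those $P\in\fh_{m,d}$ for which $P\iota=\iota\bar P$ with some $\bar P\in\cD$ of degree $d-mr$.
Such a $\bar P$ is unique.
Lemma~\ref{lem:Hecke} holds equivariantly for $\bbC^2$, where $P([0])=P$.
Together with Theorem~\ref{thm:plane}, it shows that $\mathfrak a=\bigoplus\mathfrak a_{m,d}$ contains $J_{\pm1}$ and $\fd$, with the stated images.
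Clearly $\mathfrak a$ is an $R$-subalgebra closed under $\{\ ,\ \}$.

Consider a sum (\ref{eq:sum}) with $X_j,Y_j\in\mathfrak a$.
The degree of $\bar Y_j$ tends to $-\infty$, so $\sum_j\bar X_j\bar Y_j$ is pointwise finite on $\Lambda$ and lies in $\cD$.
On the other side, only finitely many terms of $\sum_jX_jY_j$ contribute to a given factor $F_n$.
Hence the two sums are intertwined by $\iota$.
Thus $\mathfrak a$ is saturated, and it contains $\fU$.
Finally, $J_0$ acts as $\sum_ia_i=p_1$.
\end{proof}

We use the same letter for an element of $\fU$ and its image in $\cD$.
By (\ref{eq:order}), $\Lambda_S$ is a representation of $\fU$ over $S$.
Hence it is a $\cW_r(S)$-module.

Let $\sigma\colon\cD\to\cD/\fm\cD=\bbC[p][[\xi]]$ be the reduction.
It takes $\{\ ,\ \}$ to the Poisson bracket with $\{\xi_k,p_j\}=\delta_{j,k}$.
Let $\ct(P)$ be the constant term of $\sigma(P)$.
The map $\ct$ is multiplicative and vanishes in nonzero degrees.

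\begin{lem}\label{lem:leading}
Let $1\leq k\leq r$.
\begin{enumerate}
\item For $n\geq1$ we have $W^{(k)}_n\cdot1=(-1)^{r-1}\delta_{k,r}\delta_{n,1}$ in $\Lambda$.
\item For $n\geq0$ the coefficient of $p_{nr+k}$ in $\sigma(W^{(k)}_{-n})$ is nonzero.
\item For $n\geq1$ the coefficient of $\xi_{nr-k+2}$ in $\sigma(W^{(k)}_n)$ is nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P_{k,n}$ be the modes of the elements $P_k$, $k\geq1$, from the proof of Proposition~\ref{prop:generation}.
Since $\cW/\fm\cW$ embeds in $\cH/\fm\cH$, we may compute their brackets modulo $\fm$ as if $P_k=\sum_ib_i^k$, using single contractions.
For $k+l>2$ this gives
\begin{equation}\label{eq:Poisson}
 \sigma\{P_{k,m},P_{l,n}\}=\frac{kl}{k+l-2}\big((k-1)n-(l-1)m\big)\,\sigma(P_{k+l-2,m+n}).
\end{equation}

The operator $W^{(k)}_n$ has degree $k-nr$.
So for $n\geq1$ it kills $1$, unless $(k,n)=(r,1)$, in which case $W^{(r)}_1\cdot1$ is a complex number $c$.
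Also $\ct(W^{(k)}_n)=0$ for all $(k,n)\neq(r,1)$ with $n\in\bbZ$.
By Newton's identities, $\sum_n\ct(P_{k,n})z^{-n}$ is the $k$-th power sum of the roots of $u^r+(-1)^rcz^{-1}$.

From the definition of $\sff_j$ we have $\{p_3,\sff_j\}=6\sff_{j+1}+3\kappa\sff_j$, and $\sigma(p_3)=\sigma(P_{3,0})$ by (\ref{eq:C}).
Starting from $\sff_0=P_{1,1}$, formula (\ref{eq:Poisson}) gives $\sigma(\sff_j)=\sigma(P_{j+1,1})/(j+1)$.
Since $\ct(\sff_{r-1})=1$, we get $\ct(P_{r,1})=r$.
Therefore $c=(-1)^{r-1}$, which proves 1.
It also follows that $\ct(P_{nr,n})=r$ for all $n\geq1$.

Each $j\geq2$ can be written uniquely as $j=nr+k$ and as $j=n'r-k'+2$, with $1\leq k,k'\leq r$, $n\geq0$ and $n'\geq1$.
Put $X=P_{k',n'}$ and $Y=P_{k,-n}$.
By homogeneity, the linear part of $\sigma(X)$ is a multiple of $\xi_j$, and that of $\sigma(Y)$ is a multiple of $p_j$.
The product of the two coefficients is $\ct\{X,Y\}$.
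If $k=k'=1$, then $n=n'\geq1$ and $\{X,Y\}=-rn$.
Otherwise $k+k'-2=(n'-n)r>0$, which forces $k>1$, and (\ref{eq:Poisson}) gives
\[
 \ct\{X,Y\}=-\frac{kk'r}{k+k'-2}\big((k'-1)n+(k-1)n'\big)\neq0.
\]
So both coefficients are nonzero.
The remaining case $j=1$ of assertion 2 is the equality $J_0=p_1$.

Finally, for $k\leq r$ the element $P_k-(-1)^{k-1}kW^{(k)}$ is, modulo $\fm\cW$, a sum of products of at least two elements $W^{(l)}$ with $l<r$.
The modes of these $W^{(l)}$ have no constant term, so the modes of the products have no linear part.
This proves 2 and 3.
\end{proof}

Call a vector $v$ of a $\cW_r(S)$-module a \emph{Whittaker vector} if
\[
 W^{(k)}_n(\gamma)v=(-1)^{r-1}\delta_{k,r}\delta_{n,1}\Big(\int_S\gamma\Big)v\qquad\text{for all }n\geq1.
\]

\begin{thm}\label{thm:Whittaker}
The element $1\in\Lambda_S$ is a Whittaker vector.
The ordered monomials in the $W^{(k)}_{-n}(\gamma)$ with $n\geq0$, applied to $1$, form a basis of $\Lambda_S$.
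Consequently $\Lambda_S$ is the universal module generated by a Whittaker vector.
\end{thm}
\begin{proof}
The first assertion is Lemma~\ref{lem:leading} (1).
Let $j=nr+k$.
By (\ref{eq:order}), $W^{(k)}_{-n}(\gamma)$ raises the order by at most $j$.
The part raising it by exactly $j$ is multiplication by $w_j(\gamma)$, where $w_j=\sigma(W^{(k)}_{-n})|_{\xi=0}$.
By Lemma~\ref{lem:leading} (2), $w_j(\gamma)$ is a nonzero multiple of $p_j(\gamma)$ plus a polynomial in the $p_i(\delta)$ with $i<j$.
Each $j\geq1$ occurs once, so the $w_j(\gamma)$ freely generate $\Lambda_S$.
This gives the basis.
By $(*)$, the same monomials span every module generated by a Whittaker vector, which gives the universality.
\end{proof}

\section{Stable sheaves}\label{sec:stable}

Fix $H$ and $\mathcal L$ with $\gcd(r,\mathcal L\cdot H)=1$.
We take $M_n$ to be the stack of slope stable torsion-free sheaves $E$ of rank $r$ with $c_2(E)=n$, together with an isomorphism $\det E\cong\mathcal L$.
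It is a $\mu_r$-gerbe over the usual projective moduli space, and it carries a canonical universal sheaf.
It is empty for $n\ll0$.
The trace-free obstruction theory gives the class $[M_n]^{\vir}$.
Put
\[
 H^{\taut}=\bigoplus_n\Lambda_S\cap[M_n]^{\vir}\subset\bigoplus_nH_*(M_n).
\]
We define a pairing on $H^{\taut}$, for which different summands are orthogonal, by
\[
 \big(g\cap[M_n]^{\vir},\,h\cap[M_n]^{\vir}\big)=(-1)^{rn}\int_{[M_n]^{\vir}}gh.
\]

\begin{thm}\label{thm:stable}
The space $H^{\taut}$ is a $\cW_r(S)$-module by the formula
\begin{equation}\label{eq:descend}
 P(\gamma)\big(g\cap[M_n]^{\vir}\big)=(P(\gamma)g)\cap[M_{n-m}]^{\vir}\qquad(P\in\fU_{m,d}).
\end{equation}
The operators $J_{\pm1}(\gamma)$ and $\fd(\gamma)$ are $\fq_{\pm1}(\gamma)$ and the cap product with $p_3(\gamma)$.
The formal sum $\sum_n[M_n]^{\vir}$ is a Whittaker vector, and $\theta(P)(\gamma)$ is adjoint to $P(\gamma)$.
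\end{thm}
\begin{proof}
We first check that
\begin{equation}\label{eq:virtual}
 \pi^![M_n]^{\vir}=\pi'^![M_{n+1}]^{\vir}\quad\text{in }H_*(Z_n).
\end{equation}
The class $[M_n]^{\vir}$ is the virtual class of the fibre over $\mathcal L$ of the determinant map on the derived stack of stable sheaves \cite{STV}.
Consider the derived stack of exact triangles $E'\to E\to\cO_x\otimes L$ with $E$ and $E'$ stable.
Such a triangle is given either by a map $E\to\cO_x\otimes L$ or by a map $\cO_x\otimes L\to E'[1]$.
So this stack is the derived zero locus in each of the two descriptions of Section~\ref{sec:Hecke}; see \cite{J} and \cite[Section~2]{MMSV}.
The family $\cO_x\otimes L$ is pulled back from the smooth base $S\times B\mathbb G_m$, over which it is supported in codimension two.
Hence its determinant is canonically trivial, and fixing $\det E$ is the same as fixing $\det E'$.
By the functoriality of virtual pull-backs \cite{Kh}, both sides of (\ref{eq:virtual}) equal the virtual class of the resulting derived stack.

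By (\ref{eq:virtual}) and Lemma~\ref{lem:Hecke}, we have
\begin{align*}
 \fq_{-1}(\gamma)(g\cap[M_n]^{\vir})&=(\se(\gamma)g)\cap[M_{n+1}]^{\vir},\\
 \fq_1(\gamma)(g\cap[M_{n+1}]^{\vir})&=(\sff(\gamma)g)\cap[M_n]^{\vir}.
\end{align*}
Let $I_n\subset\Lambda_S$ be the annihilator of $[M_n]^{\vir}$.
Then $P(\gamma)I_n\subset I_{n-m}$ for $P=J_{\pm1}$ and $P=\fd$.
By Lemma~\ref{lem:density} this holds for every $P\in\fU_{m,d}$.
Thus (\ref{eq:descend}) defines a representation of $\fU$ over $S$, and Theorem~\ref{thm:vertex} applies.
The Whittaker property follows from Theorem~\ref{thm:Whittaker}.

By (\ref{eq:virtual}) and the projection formula, $\fq_1(\gamma)$ and $\fq_{-1}(\gamma)$ are adjoint.
The cap product with $p_3(\gamma)$ is self-adjoint.
The elements $P$ such that $\theta(P)(\gamma)$ is adjoint to $P(\gamma)$ for all $\gamma$ form a saturated subalgebra.
Indeed, products and brackets are covered by (\ref{eq:transfer}) and the symmetry of $\Delta_2\gamma$.
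For a sum (\ref{eq:sum}), both $Y_j$ and $\theta(X_j)$ have mode numbers tending to $\infty$, so both sides of the required identity are finite sums.
This proves the last assertion.
\end{proof}

\begin{rem}
If $S$ is a K3 or a del Pezzo surface, then $M_n$ is smooth of the expected dimension, and its cohomology is generated by the K\"unneth components of the Chern character of the universal sheaf \cite{Ma,Be}.
In these cases $H^{\taut}$ is the whole homology.
\end{rem}

Let $\Lambda_S^{\leq r}$ be the subalgebra generated by the $p_k(\gamma)$ with $k\leq r$.
Its image in $H^*(M_n)$ is generated by the K\"unneth components of $c_2(\cE),\ldots,c_r(\cE)$.
We call the integrals of its elements \emph{Donaldson invariants}.

\begin{cor}\label{cor:constraints}
For $m\geq1$ and $g\in\Lambda_S$ we have
\begin{equation}\label{eq:constraints}
 \int_{[M_n]^{\vir}}W^{(k)}_{-m}(\gamma)g=-\delta_{k,r}\delta_{m,1}\Big(\int_S\gamma\Big)\int_{[M_{n-1}]^{\vir}}g.
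\end{equation}
For every $g\in\Lambda_S$ there are $g_0,g_1,\ldots\in\Lambda_S^{\leq r}$, almost all zero and independent of $n$, $H$ and $\mathcal L$, such that
\[
 \int_{[M_n]^{\vir}}g=\sum_{i\geq0}\int_{[M_{n-i}]^{\vir}}g_i.
\]
\end{cor}
\begin{proof}
Pair $W^{(k)}_{-m}(\gamma)(g\cap[M_{n-m}]^{\vir})$ with $[M_n]^{\vir}$ and move the operator to the other side.
By (\ref{eq:theta}) and Lemma~\ref{lem:leading} (1), $\theta(W^{(k)}_{-m})\cdot1=(-1)^{r-1}\delta_{k,r}\delta_{m,1}$.
The pairing contributes a further sign $(-1)^r$, and we obtain (\ref{eq:constraints}).

By the proof of Theorem~\ref{thm:Whittaker}, $\Lambda_S$ is generated over $\Lambda_S^{\leq r}$ by the $w_j(\gamma)$ with $j>r$.
Hence any $g$ is a sum of an element of $\Lambda_S^{\leq r}$, of terms $W^{(k)}_{-m}(\gamma)g'$ with $m\geq1$, and of an element $g''$, where $g'$ and $g''$ have smaller order than $g$.
We conclude by (\ref{eq:constraints}) and induction on the order.
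\end{proof}

\section{Quot schemes}\label{sec:Quot}

For a vector bundle $E$ of rank $r$ on $S$, the \emph{Verma module} $\mathbb M(E)$ is the universal $\cW_r(S)$-module generated by a vector $v$ with
\[
 W^{(k)}_n(\gamma)v=0\quad(n\geq1),\qquad U^{(k)}_0(\gamma)v=\Big(\int_S\gamma\,c_k(E)\Big)v.
\]
Let $\mathsf S_n$ be the vector space with basis the ordered monomials of mode number $-n$ in the $W^{(k)}_{-m}(\gamma)$ with $m\geq1$.
By $(*)$, the space $\mathsf S=\bigoplus_n\mathsf S_n$ maps onto $\mathbb M(E)$.
If $b_+$ and $b_-$ are the dimensions of the even and odd parts of $A$, then
\begin{equation}\label{eq:character}
 \sum_n\dim\mathsf S_n\,t^n=\prod_{m\geq1}\frac{(1+t^m)^{rb_-}}{(1-t^m)^{rb_+}}.
\end{equation}

We use two known results.
By \cite{JKMRS}, the direct image of the constant mixed Hodge module under $\Quot_S(E,n)\to\operatorname{Sym}^nS$ is pure of weight zero.
Hence $H^i(\Quot_S(E,n))$ is pure of weight $i$.
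By \cite{Mo}, the classes in the Grothendieck ring of varieties satisfy
\[
 \sum_n[\Quot_S(E,n)]\,t^n=\operatorname{Exp}\Big(\frac{[S][\mathbb P^{r-1}]\,t}{1-[\mathbb A^r]\,t}\Big).
\]
By purity, the Betti numbers can be read from the virtual Poincar\'e polynomial of this formula.
Comparing with (\ref{eq:character}), we get
\begin{equation}\label{eq:Betti}
 \dim H_*(\Quot_S(E,n))=\dim\mathsf S_n.
\end{equation}

We state the theorem in families.
Let $B$ be a connected Deligne-Mumford stack of finite type, and let $E$ be a vector bundle of rank $r$ on $S\times B$.
Let $q\colon Q_n\to B$ be the relative Quot scheme of quotients of length $n$, so that $Q_0=B$ and $Q_n=\emptyset$ for $n<0$.

\begin{thm}\label{thm:Quot}
The space $\bigoplus_nH_*(Q_n)$ is a representation of $\fU$ over $S$, and hence a $\cW_r(S)$-module, in which $J_{\pm1}(\gamma)$ and $\fd(\gamma)$ act by $\fq_{\pm1}(\gamma)$ and by the cap product with $p_3(\gamma)$.
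On $H_*(B)$, the positive modes vanish and $U^{(k)}_0(\gamma)$ is the cap product with $\int_S\gamma\,c_k(E)$.
The action map
\[
 \mathsf S_n\otimes H_*(B)\to H_*(Q_n)
\]
is bijective.
In particular, when $B$ is a point,
\[
 \bigoplus_nH_*(\Quot_S(E,n))\cong\mathbb M(E).
\]
\end{thm}
\begin{proof}
\noindent$\bullet$ \emph{The action on a quotient.}
Define $\Phi\colon H_*(Q_n)\to\Hom(\Lambda_S,H_*(B))$ by
\[
 \Phi(\zeta)(g)=(-1)^{rn}(-1)^{|\zeta||g|}\,q_*(g\cap\zeta),
\]
and let $V_n$ be its image, a finite-dimensional space.
By Lemma~\ref{lem:Hecke}, $\Phi$ intertwines $\fq_{-1}(\gamma)$ with the transpose of $\sff(\gamma)$, and $\fq_1(\gamma)$ with the transpose of $\se(\gamma)$.
It also intertwines the cap product with $p_3(\gamma)$ with the transpose of $p_3(\gamma)$.

For $P\in\fU_{m,d}$, let $P(\gamma)$ act on $\Hom(\Lambda_S,H_*(B))$ as the transpose of $\theta(P)(\gamma)$.
If $\phi\in V_n$, then Lemma~\ref{lem:density} shows that $P(\gamma)\phi$ agrees with an element of $V_{n-m}$ on any finite subset of $\Lambda_S$.
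Since $V_{n-m}$ is finite-dimensional, $P(\gamma)\phi$ belongs to it.
Transposing (\ref{eq:transfer}) and using $V_n=0$ for $n<0$, we see that $\bigoplus_nV_n$ is a representation of $\fU$ over $S$.

The positive modes kill $V_0\cong H_*(B)$.
The element $U^{(k)}_0\cdot1\in\Lambda$ has degree $k\leq r$, and by (\ref{eq:cylinder}) its value on $M(r,0)$ is $e_k(a_1,\ldots,a_r)$.
So it is the polynomial in $p_1,\ldots,p_k$ which expresses the Chern class $c_k$.
Evaluating at $1\in\Lambda_S$ and using (\ref{eq:theta}), we obtain the stated action of $U^{(k)}_0(\gamma)$ on $V_0$.

\smallskip
\noindent$\bullet$ \emph{The map $\mathsf S_n\otimes H_*(B)\to V_n$ is injective.}
For $m\geq1$ and $1\leq k\leq r$, put $j=mr-k+2$ and
\[
 D_j=\theta(W^{(k)}_{-m})-(-1)^{r-1}\delta_{k,r}\delta_{m,1}\in\cD.
\]
Each $j\geq2$ occurs once.
The operator $D_j$ has degree $2-j$ and kills $1$, so each of its terms contains a derivative.
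By (\ref{eq:order}), $D_j(\gamma)$ lowers the order by at least $j$.
By (\ref{eq:theta}) and Lemma~\ref{lem:leading} (3), the part lowering it by exactly $j$ is a vector field
\[
 v_j(\gamma)=c_j\xi_j(\gamma)+\sum_{i>j}(f_{ij}\xi_i)(\gamma),
\]
where $c_j\neq0$ and $f_{ij}\in\bbC[p]$ is homogeneous of degree $i-j$.

At the origin $p=0$, these vector fields take the linearly independent values $c_j\xi_j(\gamma)$.
Filtering by the number of derivatives, we see that the ordered monomials $v^\mu$ in the $v_j(\gamma)$, followed by evaluation at the origin, are linearly independent functionals on $\Lambda_S$.
Let $|\mu|$ be the sum of the indices $j$ in $v^\mu$.
The corresponding functional vanishes on homogeneous elements of order different from $|\mu|$.
Hence the $v^\mu$ with $|\mu|=N$ are linearly independent functionals on the elements of order $N$.

Suppose that $\sum_\mu\Phi(\zeta_\mu)\circ D^\mu=0$ for finitely many nonzero $\zeta_\mu\in H_*(B)$, where $D^\mu$ is the ordered monomial in the $D_j(\gamma)$ corresponding to $v^\mu$.
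Let $N$ be the least $|\mu|$ which occurs, and evaluate at a homogeneous element $g$ of order $N$.
The terms with $|\mu|>N$ vanish, and for $|\mu|=N$ the element $D^\mu g$ is the scalar $v^\mu g$.
Thus $\sum_{|\mu|=N}(v^\mu g)\zeta_\mu=0$ for all such $g$, which is a contradiction.
The monomials in the $\theta(W^{(k)}_{-m})(\gamma)$ are related to the $D^\mu$ by a unitriangular matrix.
This proves the injectivity.

\smallskip
\noindent$\bullet$ \emph{The case of a point.}
By the previous step and (\ref{eq:Betti}), we have
\[
 \dim\mathsf S_n\leq\dim V_n\leq\dim H_*(Q_n)=\dim\mathsf S_n.
\]
Hence $\Phi$ is injective, and $\mathsf S_n\to V_n\cong H_*(Q_n)$ is bijective.
This bijection factors through the surjection $\mathsf S\to\mathbb M(E)$, so the module is $\mathbb M(E)$.
Dually, $\Lambda_S\to H^*(Q_n)$ is surjective.
Its kernel is the annihilator of $V_n$, which depends on $E$ only through its Chern classes.

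\smallskip
\noindent$\bullet$ \emph{The general case.}
The Chern classes of $E$ along $S$ are constant on $B$.
By the previous step, one set of homogeneous elements of $\Lambda_S$ restricts to a basis of the cohomology of every fibre of the proper map $q$.
Therefore $Rq_*\bbC$ is a direct sum of $\dim\mathsf S_n$ shifted constant sheaves, and $\dim H_*(Q_n)=\dim\mathsf S_n\cdot\dim H_*(B)$.
The same dimension count finishes the proof.
\end{proof}

By (\ref{eq:theta}), the proof also gives a presentation of the cohomology ring.

\begin{cor}\label{cor:ring}
Let $E$ be a vector bundle of rank $r$ on $S$, and let $\varepsilon\colon\Lambda_S\to\bbC$ be the evaluation at $E$.
The ring $H^*(\Quot_S(E,n))$ is the quotient of $\Lambda_S$ by the ideal of those $g$ such that $\varepsilon(Pg)=0$ for every product $P$ of positive modes of total mode number $n$.
In particular, it depends only on $r$, $n$, the ring $H^*(S)$ with its intersection form, $K_S$, and $c(E)$.
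\end{cor}

We end by returning to the whole homology of the spaces $M_n$.
Let $N_j\subset M_j$ be the open substack of locally free sheaves, that is, the moduli space of instantons.
Filter $H_*(M_n)$ by the images of the homology of the closed substacks where $c_2(E^{\vee\vee})\leq j$.

\begin{cor}\label{cor:instanton}
For every surface $S$, there is a spectral sequence of $\cW_r(S)$-modules with first page $\bigoplus_j\mathsf S\otimes H_*(N_j)$ and limit $\bigoplus_n\operatorname{gr}H_*(M_n)$.
On each page, $J_{\pm1}(\gamma)$ is induced by $\fq_{\pm1}(\gamma)$.
\end{cor}
\begin{proof}
Take the spectral sequence of the filtration by closed substacks.
Up to nilpotents, the stratum of $M_n$ where $c_2(E^{\vee\vee})=j$ is the relative Quot scheme of length $n-j$ over $N_j$, by \cite[Lemma~9.6.1]{HL}.
Theorem~\ref{thm:Quot} therefore identifies the first page and makes it a representation of $\fU$ over $S$.

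Hecke modifications do not change $E^{\vee\vee}$.
So the operators $\fq_{\pm1}(\gamma)$ and the cap products with $p_3(\gamma)$ act on the spectral sequence.
For fixed $n$ the first page is finite-dimensional.
By Lemma~\ref{lem:density}, each $P(\gamma)$ acts on it as a polynomial in these operators.
Hence $P(\gamma)$ descends to every page and commutes with the differentials.
\end{proof}

\end{document}
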